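# Three points whose convex hull is all of Teichmüller space

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all but finitely many surfaces of finite type, Teichmüller space contains three points whose convex hull in the Teichmüller metric is the whole space. This answers a question of Masur.

## 1. Introduction

Let $\mathcal T=\mathcal T_{g,n}$ be the Teichmüller space of a surface of genus $g$ with $n$ punctures, with the Teichmüller metric. A set is *convex* if it contains the geodesic segment between any two of its points. The *convex hull* of a set is the smallest convex set containing it; no closure is taken.

Masur asked whether the convex hull of three points can be the whole space. A weaker form of the question asks whether the hull of a finite set can fail to be compact (see [Ma1], [LR], [FR], [C+]). The best previous results are the following.

* Balls are quasi-convex (Lenzhen–Rafi [LR]).
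* If $\dim_{\mathbb C}\mathcal T>1$, some balls are not convex (Fortier Bourque–Rafi [FR]).
* In the real two-dimensional Teichmüller spaces of the pentagon and the punctured triangle, hulls of compact sets are bounded (Chen, Chernov, Flores, Fortier Bourque, Lee and Yang [C+]).

To my knowledge, neither form of the question had been decided for any $\mathcal T_{g,n}$ of complex dimension greater than one.

**Theorem.** *There is an integer $n_0$ such that, whenever $2g+n\ge n_0$, there are three points in $\mathcal T_{g,n}$ whose convex hull is $\mathcal T_{g,n}$. Two of them can be taken at distance $80$, and the third arbitrarily close to their midpoint.*

This includes all closed surfaces of large genus. We do not compute $n_0$, and the finitely many remaining spaces of dimension greater than one are not decided here.

**Corollary.** *If $2g+n\ge n_0$, every function $\mathcal T_{g,n}\to\mathbb R$ that is convex along Teichmüller geodesics is constant.*

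Indeed, such a function is bounded above by its maximum at the three points, and a convex function on a line that is bounded above is constant.

**Method.** The starting point is the key idea of Rafi [Ra], which builds on Minsky [Mi1]. The collar of a short curve splits into flat and expanding annuli, and an expanding annulus keeps the curve short while a neighbouring subsurface moves. We prove an additive version: the expanding annuli change the complex modulus of the collar by only a bounded amount (Lemma 3).

Behind such annuli we use Runge's theorem to steer two four-punctured spheres almost arbitrarily, while a third carries the area. Prescribing different pieces independently is in the spirit of the slit construction of [FR] and of Minsky's product regions [Mi2].

Sections 3 and 4 construct these geodesics on punctured spheres. Section 5 shows that certain bounded sets, called seeds, grow under taking hulls. Section 6 produces a seed from three points, and Section 7 shows that a seed generates everything. Section 8 treats positive genus.

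## 2. Conventions

The unit disc $\Delta$ has the hyperbolic metric with $d(0,\lambda)=\operatorname{artanh}|\lambda|$. Write $B_\rho$ for the open ball of radius $\rho$ about $0$, and $r_t=\tanh t$. Since $\operatorname{artanh}(r_t^2)=\frac12\log\cosh 2t$,
$$r_t^2>r_{t-1/2}.\tag{1}$$

A nonzero integrable holomorphic quadratic differential $q$ on $X$ gives the Beltrami coefficient $\mu_q=\bar q/|q|$ and the *Teichmüller disc* $X(\lambda)=X^{\lambda\mu_q}$, $\lambda\in\Delta$. The path $t\mapsto X(r_t)$ is a unit speed geodesic. **All estimates below are for $|\lambda|\le r_{50}$.**

We use the following standard facts freely.

* Geodesic segments are unique and depend continuously on their endpoints. The exponential map at each point is a homeomorphism.
* The Teichmüller metric is the Kobayashi metric (Royden).
* Normalized quasiconformal maps of bounded dilatation form a compact family. They depend holomorphically on the Beltrami coefficient, and continuously under convergence in measure.

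**Lemma 1.** *Let $C$ be convex and $\emptyset\ne U\subset C$. Suppose that a dense subset of the rays starting in $U$ meet $\operatorname{int}C$ at arbitrarily large times. Then $C=\mathcal T$.*

*Proof.* Radial contraction towards a point of $C$ is a homeomorphism taking $C$ into $C$. So these rays lie in $\operatorname{int}C$ after time $0$, and $\operatorname{int}C$ is dense. Given $Y\in\mathcal T$, the geodesic reflection $\iota$ in $Y$ is a homeomorphism. Hence $\operatorname{int}C$ meets $\iota(\operatorname{int}C)$, and $Y$ is the midpoint of two points of $C$. ∎

## 3. Estimates on a cylinder

On $\mathbb C/\mathbb Z$ we use the coordinates $s$ and $u=e^{-2\pi is}$, and call $\operatorname{Im}s$ the *height*. An interval $I=[a,b]$ also denotes the slab of points with heights in $I$.

Let $\mu$ be a coefficient on the cylinder with $\|\mu\|_\infty\le r<1$. Let $F:\mathbb C\to\mathbb C$ be a quasiconformal map with coefficient $\mu$ and $F(s+1)=F(s)+1$. The *displacement across $I$* is
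$$\delta_I(\mu)=(F(ib)-ib)-(F(ia)-ia).$$
It is holomorphic in $\mu$ and additive in $I$.

**Lemma 2.** *With constants depending only on $r$:*

(a) *$F(s)-s$ has oscillation $O(1)$ on every slab of height at most one.*

(b) *If $\mu=\mu'$ on $I$, then $\delta_I(\mu)-\delta_I(\mu')=O(1)$.*

(c) *If $I$ is divided into slabs of height at most one, and $|\mu-\mu'|\le\varepsilon_l$ on the $l$-th, then $\delta_I(\mu)-\delta_I(\mu')=O(1+\sum\varepsilon_l)$.*

*Proof.* Part (a) follows from periodicity and compactness.

For (b), let $F'$ correspond to $\mu'$ and put $\phi=F'\circ F^{-1}$. The function $\phi(s)-s$ is periodic and holomorphic on $F(I)$. Its mean is therefore the same on all horizontal circles in $F(I)$. By (a), either $F(I)$ has bounded height, or it contains such circles within $O(1)$ of both ends. Applying (a) to $\phi$ proves (b).

By (a), (b) and additivity, changing the coefficient on a single slab of height at most one changes $\delta_I$ by $O(1)$. This also holds for coefficients of norm at most $(1+r)/2$. By the Schwarz lemma, a change of size $\varepsilon_l$ on that slab changes $\delta_I$ by $O(\varepsilon_l)$. Summing and using (b) gives (c). ∎

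For $b=|b|\eta\ne0$ define
$$E(b,\lambda)=\frac{-2i\lambda b}{1+\lambda\eta}=\frac{-2i\lambda|b|}{\bar\eta+\lambda},\qquad E(0,\lambda)=0.$$
We apply $E$ to vectors coordinatewise. Direct calculation gives
$$E(b,\lambda)-E(b,-\lambda)=\frac{-4i\lambda|b|}{\bar\eta-\lambda^2\eta},\qquad E(b,\lambda)+E(b,-\lambda)=\frac{4i\lambda^2|b|}{\bar\eta^2-\lambda^2}.\tag{2}$$
For $0<\lambda<1$, the maps $b\mapsto E(b,\lambda)$ and $b\mapsto E(b,\lambda)-E(b,-\lambda)$ are positively homogeneous bi-Lipschitz homeomorphisms of $\mathbb C$. This is because their denominators trace a circle and an ellipse around $0$.

Write $\mu_f=\bar f/|f|$ for the coefficient of $f\,ds^2$. If $f$ has winding number $k$ on a circle $|u|=\text{const}$, its *wobble* there is the oscillation of $\arg(fu^{-k})$. A rational function with $\nu$ zeros and poles in $\mathbb C^*$ has wobble at most $\pi\nu$.

**Lemma 3 (flat and expanding annuli).** *Let $f$ be holomorphic near a closed slab $I$. Suppose that it has at most $\nu$ zeros in $I$, none on the boundary, and wobble at most $\nu$ on both boundary circles. Then for every subinterval $I'\subset I$ there is $b\in\mathbb C$ with*
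$$\delta_{I'}(\lambda\mu_f)=E(b,\lambda)+O_\nu(1).$$
*One can take $b=0$ if the two boundary winding numbers are both positive or both negative. One can also take $b=0$ if $f$ has mean zero on horizontal circles.*

*Proof.* First let $f=cu^k$, so that $\mu_f=\eta e^{2\pi ik\operatorname{Re}s}$ with $|\eta|=1$.

If $k\ne0$ (an expanding annulus), a solution of the Beltrami equation is $F(s)=s+\varphi(\operatorname{Re}s)$, where $\varphi'=2\lambda\mu_f/(1-\lambda\mu_f)$. This derivative is bounded and has mean zero, so $\varphi$ is periodic and the displacement vanishes.

If $k=0$ (a flat annulus), $F$ is affine, and the displacement across a slab of height $L$ is $E(L\eta,\lambda)$.

In general, put $f_1=cu^k\prod(1-u/a)$, where $a$ runs over the zeros in $I$ and $k$ is the winding number at the bottom. Then $\log(f/f_1)$ is single valued and holomorphic. Choose $c$ to make its mean zero. Its imaginary part is $O_\nu(1)$ on the boundary, hence $O_\nu(e^{-2\pi\operatorname{dist}(s,\partial I)})$ inside.

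The heights $y_a$ of the zeros cut $I$ into at most $\nu+1$ intervals. On each, $\arg f_1$ differs from the argument of a monomial by $O(\sum_a e^{-2\pi|\operatorname{Im}s-y_a|})$. The exponents of these monomials increase strictly, so at most one is zero. Lemma 2(c) now gives the formula.

If the winding numbers have the same sign, no exponent is zero. If $f$ has mean zero, an interval with exponent zero has length $O_\nu(1)$, since otherwise $\arg f$ would be within $\pi/4$ of a constant on a whole circle. ∎

Next we construct coefficients with prescribed effect. A coefficient $\lambda\chi$ depending only on height has the solution
$$F(s)=s+\int_0^{\operatorname{Im}s}\frac{-2i\lambda\chi(y)}{1+\lambda\chi(y)}\,dy.\tag{3}$$

**Lemma 4.** *Let $h$ be holomorphic near $\bar\Delta$, with $\operatorname{Im}h>0$. There is a unimodular function $\chi_h$ on $[0,1]$, depending continuously on $h|_{\bar\Delta}$, such that*
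$$h(\lambda)-h(0)=\operatorname{Im}h(0)\int_0^1\frac{-2i\lambda\chi_h(y)}{1+\lambda\chi_h(y)}\,dy .$$

*Proof.* Let $\theta(y)$ be the inverse distribution function of the probability measure $\operatorname{Im}h(e^{i\theta})\,d\theta/(2\pi\operatorname{Im}h(0))$. Put $\chi_h(y)=-e^{-i\theta(y)}$. The identity is then the Schwarz integral formula. ∎

**Lemma 5.** *Let $\mu_\omega$ be unimodular functions on the slab $[-L,L]$, depending continuously in $L^1$ on $\omega$ in a compact metric space. Let $R=e^{2\pi L}$ and $\varepsilon>0$. There are $N$ and polynomials $P=P_{\omega,\theta}$, continuous in $\omega$ and $\theta\in S^1$, with constant term $1$ and leading term $(u/2R)^N$, such that*

* *$\mu_{\theta uP}$ is within $\varepsilon$ of $\mu_\omega$ in $L^1$ of the slab;*
* *$|P-1|\le\frac12$ for $|u|\le1/R$;*
* *$|P/(u/2R)^N-1|\le\frac12$ for $|u|\ge4R$.*

*Proof.* We need $P$ to be close in measure on the slab to $\psi=\bar\theta\,\bar\mu_\omega\bar u/|u|$.

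Fix the parameters. Approximate $\psi$ in measure by a function that is constant on each of finitely many disjoint closed squares in $1/R<|u|<R$. The union of these squares and the disc $|u|\le1/R$ has connected complement. Runge's theorem gives a polynomial arbitrarily close in measure to $\psi$ and within $\frac14$ of $1$ on that disc. We may arrange that its constant term is $1$.

Cover the parameter space by finitely many open sets on each of which $\psi$ varies little in $L^1$. Choose a sufficiently good polynomial for each, and combine them by a partition of unity. Finally add $(u/2R)^N$ with $N$ large. This term is negligible on $|u|\le R$ and dominates on $|u|\ge4R$. ∎

## 4. Geodesics on punctured spheres

Mark the sphere at $0,p_1,\dots,p_{e+1},\infty$, where $p_j=e^{-2\pi is_j}$. Call $z_j=s_{j+1}-s_j$ the $j$-th *gap*. Then $\mathcal T_{0,e+3}$ is the universal cover of
$$\{z\in\mathbb C^e:\ z_j+\dots+z_k\notin\mathbb Z\text{ for all }j\le k\}.$$
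Fix a lift of $\{\operatorname{Im}z_j>0\text{ for all }j\}$, the *base chamber*.

Let $\pi:\Delta\to\mathbb C\setminus\mathbb Z$ be a universal covering with $\pi(0)=\frac12$. Identify the upper half-plane $\mathbb H$ with its lift adjacent to $0$, which is a convex ideal polygon. Let $w_j:\mathcal T\to\Delta$ be the lift of $z_j$ taking the base chamber into $\mathbb H$. This is the forgetful map to $\mathcal T_{0,4}=\Delta$ that remembers $0,p_j,p_{j+1},\infty$.

Let $J$ be a set of gaps, no two consecutive. For each $\rho$ and all large $D$, the simply connected domain
$$B_\rho^J\times\{\operatorname{Im}z_k>D:\ k\notin J\}$$
lifts to $\mathcal T$ compatibly with the base chamber. The lift is a holomorphic chart with coordinates $w=(w_j)_{j\in J}$ and $z=(z_k)_{k\notin J}\in\mathbb C^m$.

The *depth* of a point is $\min_{k\notin J}\operatorname{Im}z_k$. A statement holds for *deep* points if, for bounded $w$, it holds once the depth exceeds a threshold. The threshold may depend on the surface and on parameters already chosen, but not on any convex set under discussion. An $o(1)$ term can be made arbitrarily small by raising the threshold.

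The next proposition uses polynomials whose degrees depend only on the parameters $\rho,\varepsilon,V$ in its statement. We will apply it for finitely many values of these parameters, all independent of the surface. Let $N_{\max}$ be the largest degree that occurs. Call $J$ *sparse* if distinct elements differ by at least $N_*=2N_{\max}+20$. We assume $e\ge20N_*$. The constants $A$ and $A_0$ below depend neither on $N_*$ nor on the surface, so this choice is not circular.

**Proposition 6.** *Let $J$ be a sparse triple.*

**(A)** *A segment of bounded length starting at a sufficiently deep point stays in the chart and is deep. Its endpoints satisfy $d(X,X')\ge\max_j d(w_j,w'_j)-o(1)$. For deep points with $|z-z'|=o(\text{depth})$,*
$$d(X,X')=\max_{j\in J}d(w_j,w_j')+o(1).$$

**(B)** *For every Teichmüller disc centred at a deep point there is $b\in\mathbb C^m$ with*
$$z(\lambda)-z(0)=E(b,\lambda)+O(1).$$
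*The constant may depend on the surface and on the bound for $w$.*

**(C)** *Given $\rho$ and $\varepsilon$, there is $A=A(\rho,\varepsilon)$ with the following property. Let $X$ be deep with $w\in B_\rho^J$. Let $h_j:\Delta\to\Delta$, $j\in J$, be holomorphic with $h_j(0)=w_j$, and suppose that $h_i$ is an automorphism for a given $i\in J$. Then there is a Teichmüller disc centred at $X$, depending continuously on $(X,h)$, with*
$$d(w_j(\lambda),h_j(\lambda))<\varepsilon,\qquad d(w_i(\lambda),h_i(\lambda))=o(1),\qquad \|z(\lambda)-z(0)\|_\infty\le A.$$

**(D)** *There is an absolute constant $A_0$ with the following property. Let $V>0$, $|v|\le V$ and $k\notin J$. Every deep $X$ with $w\in B_{12}^J$ is the centre of a Teichmüller disc with*
$$|z_k(\pm r_{10})-z_k(0)-v|\le A_0,$$
*and with $\|z(\lambda)-z(0)\|_\infty$ bounded in terms of $V$.*

**(E)** *The first inequality of (C) can be achieved without any $h_i$ being an automorphism, and also when $J$ is a sparse quadruple. If $J$ is a triple and $J\cup\{k\}$ is a sparse quadruple, the displayed inequality of (D) can be achieved at the same time. For this, gap $k$ need only satisfy $\operatorname{Im}z_k\ge2V+4$, provided the other gaps outside $J$ are deep.*

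*Proof.* (A) The maps $w_j:\mathcal T\to\Delta$ and $z_k:\mathcal T\to\mathbb C\setminus\mathbb Z$ are holomorphic, hence distance decreasing. This proves the first two assertions. For the upper bound on $d(X,X')$, the chart is distance decreasing on the product of $B_{\rho'}^J$ with a polydisc of radius half the depth, and $\rho'$ can be taken arbitrarily large.

(B) Every differential is $f\,ds^2$, where $f$ is rational, vanishes at $0$ and $\infty$, and has at most simple poles at the $p_j$ and no others. By Lemma 2(a), $z_k(\lambda)-z_k(0)$ is the displacement across gap $k$, up to $O(1)$. Shorten the gap by a bounded amount so that it contains no marked point and has no zeros on its boundary. Then apply Lemma 3.

*The construction for (C)–(E).* Choose a gap $i$, called the *driver*, and put
$$f_0=\frac{cu}{(u-p_i)(u-p_{i+1})}.$$
Choose also a sparse set of *targets*, each at least $N_{\max}+10$ away from $i$. For a target $j<i$, take a family of polynomials $P$ of degree $N$ from Lemma 5, and put
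$$G_j(u)=\frac{P(u/a_j)}{\prod_{l=j+3}^{j+N+2}(1-u/p_l)}.$$
Here $a_j=p_j$ if $j\in J$. Otherwise $a_j$ is a point at the middle height of gap $j$. For $j>i$, use the mirror construction under $u\mapsto1/u$. Set $f=f_0\prod G_j$.

Each $G_j$ is finite and nonzero at $0$ and $\infty$, and no pole is used twice. So $f\,ds^2$ is an integrable holomorphic quadratic differential on the punctured sphere.

Near the driver and the other targets, $G_j$ is a constant times $1+o(1)$. This constant does not depend on which polynomial of the family is chosen, since the constant and leading terms are fixed. Thus $f$ is a constant times $f_0(1+o(1))$ near the driver. Near a target $j<i$, and throughout that gap,
$$f=(\text{positive constant})\cdot\theta_j\,(u/a_j)\,P(u/a_j)\,(1+o(1)),\qquad|\theta_j|=1,\tag{4}$$
and symmetrically for $j>i$. We choose $c$ first. This determines the $\theta_j$, and we then choose the polynomials.

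Consider a gap outside $J\cup\{i\}$, shortened as in (B). The winding numbers of $f$ there are positive if the gap is below the driver and negative if it is above. By Lemma 3, the displacement across it is bounded in terms of $\rho$ and the degrees actually used. This gives the bounds on $\|z(\lambda)-z(0)\|_\infty$ in (C) and (D).

(C) Take driver $i$ and targets $J\setminus\{i\}$. The differential $f_0\,ds^2$ generates the Teichmüller disc of the $i$-th four-punctured sphere. So a suitable $\arg c$ gives $w_i(\lambda)=h_i(\lambda)+o(1)$.

The holomorphic maps $h:\Delta\to\Delta$ with $h(0)\in\bar B_\rho$ form a compact family. Replace each by $h(\beta\lambda)$, with $\beta<1$ fixed and so close to $1$ that the error is less than $\varepsilon/2$. Identify $\mathcal T_{0,4}$ with the half-plane of spheres $(\mathbb C/(\mathbb Z+\tau\mathbb Z))/\pm1$, and view $h$ in this half-plane, with $h(0)=\tau$.

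On the torus, take the function $\chi_h(2y/\operatorname{Im}\tau)$ of the height $y\in[0,\operatorname{Im}\tau/2]$, extended evenly and periodically. It descends to a unimodular coefficient $\mu^h$ on the sphere, continuous in measure in $h$. By (3) and Lemma 4, $\lambda\mu^h$ represents exactly $h(\lambda)$.

By compactness there are $L$ and $\varepsilon'$ such that every unimodular coefficient within $2\varepsilon'$ of $\mu^h$ in $L^1$ of the slab $[-L,L]$ gives a disc within $\varepsilon/2$ of $h$. Apply Lemma 5 to the family $\mu^h$ with tolerance $\varepsilon'$, and use (4). All choices are continuous in $(X,h)$.

(D) Take the single target $k$ and a driver in $J$ far from $k$. Put $L=V+1$ and $h(\lambda)=2iL+v\lambda^2/r_{10}^2$. By (3) and Lemma 4, there is a unimodular function of height on $[-L,L]$ whose displacement is $v$ at $\lambda=\pm r_{10}$. Approximate this family of functions by Lemma 5.

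By (4), continuity in measure and Lemma 2(b), the displacement across the middle slab of the gap is $v+O(1)$. On the parts of the gap where $|u/a_k|\le1/R$ or $|u/a_k|\ge4R$, the function $f$ has no zeros, nonzero winding number, and wobble at most $2$. By Lemma 3 they contribute $O(1)$. What remains has height less than one. All these constants are absolute.

(E) Take as driver a gap midway between two consecutive targets. The targets are all the elements of $J$, together with $k$ if required. The preceding arguments apply at each target. In (D), gap $k$ only needed height at least $2L+2$. ∎

Sections 5 and 6 use only (A)–(D). There we number the three elements of $J$ as $1,2,3$. We apply (C) with $\rho=40$ and an absolute $\varepsilon\le\frac14$, specified in Section 6.

By (1), whenever $d(w,w')\le9.5$ there is a holomorphic $h:\Delta\to\Delta$ with
$$h(0)=w,\qquad h(\pm r_{10})=w'.\tag{5}$$
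One takes a suitable automorphism composed with $\lambda\mapsto c\lambda^2$, $|c|<1$.

## 5. Seeds grow

**Lemma 7.** *There is an absolute constant $A_1$ with the following property. If $z$ is deep and a convex set $C$ contains $B_{12}^3\times\{z':\|z'-z\|_\infty\le A_1\}$, then $C$ contains $B_{26}^3\times\{z\}$.*

*Proof.* Suppose that $C$ contains $B_{R_1}\times B_{R_2}\times B_{R_3}$ times a polydisc. We claim that it contains
$$B_{R_1-11}\times B_{R_2+9}\times B_{R_3+9}$$
times the polydisc with radius reduced by $A$, provided all the radii lie in $[1,40]$.

At a point of the latter set, apply (C) with driver $1$. For $j=2,3$, use (5) with $w'\in B_{R_j-1/2}$. Both points $X(\pm r_{10})$ lie in the former set, so their midpoint is in $C$.

Using each driver twice gives
$$(12,12,12)\to(1,21,21)\to(10,10,30)\to(19,19,19)$$
$$\to(8,28,28)\to(17,17,37)\to(26,26,26).$$
Take $A_1=6A$. ∎

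Write $\langle\xi,z\rangle=\operatorname{Re}\sum\bar\xi_kz_k$, and $|\cdot|$ for the Euclidean norm.

**Lemma 8.** *There is $A_2$, depending on the surface, with the following property. For every unit vector $\xi\in\mathbb C^m$, every deep point $(w,z)$ with $w\in B_{12}^3$ lies on a segment whose endpoints $(w^\pm,z^\pm)$ satisfy*
$$w^\pm\in B_{26}^3,\qquad|z^\pm-z|\le A_2,\qquad\langle\xi,z^\pm-z\rangle\le-A_1\|\xi\|_1-2.$$

*Proof.* It suffices to treat a fixed $\xi$, with $3$ in place of $2$ and with $A_2$ depending on $\xi$. The same segments then work for nearby $\xi$, and the unit sphere is compact.

If $\xi$ has only one nonzero coordinate $\xi_k$, apply (D) with $v=-(A_0+A_1+3)\xi_k$. Part (A) gives $w^\pm\in B_{26}^3$. Note that $|v|$ is an absolute constant.

Suppose that $\xi$ has at least two nonzero coordinates. For such a coordinate $\xi_k$, put $\alpha_\pm=\operatorname{Re}(\bar\xi_kE(\eta,\pm r_1))$. By (2), there is a unit $\eta$ with $\alpha_++\alpha_-<0$ and $\alpha_+\ne\alpha_-$. Replacing $\eta$ by $-\eta$ exchanges $\alpha_+$ and $\alpha_-$.

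Choose opposite signs of $\alpha_+-\alpha_-$ in two coordinates, and take a positive combination in which these differences cancel. For every $\Lambda>0$ we obtain $b\in\mathbb C^m$ with
$$\langle\xi,E(b,r_1)\rangle=\langle\xi,E(b,-r_1)\rangle=-\Lambda.$$

For a deep point $(\tilde w,\tilde z)$ with $\tilde w\in\bar B_{16}^3$, consider the two points
$$\left(\frac{\tilde w_1\pm r_1}{1\pm r_1\overline{\tilde w_1}},\ \tilde w_2,\ \tilde w_3,\ \tilde z+E(b,\pm r_1)\right).$$
By (A), their distance is $2+o(1)$. Let $M(\tilde w,\tilde z)$ be their midpoint. Its $w$-coordinates are within $3$ of those of $\tilde w$.

Apply (B) at the midpoint, obtaining a vector $b'$. Subtracting the formulas for the two endpoints and using the bi-Lipschitz property after (2) gives $b'=b+O(1)$. Therefore $|z(M)-\tilde z|\le A'$, where $A'$ does not depend on $\Lambda$. Only the depth threshold depends on $\Lambda$.

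On $\bar B_{16}^3\times\{|\tilde z-z|\le A'+1\}$, join the continuous map $M$ to the identity by the coordinatewise geodesic homotopy, hyperbolic in $w$ and Euclidean in $z$. The boundary never meets $(w,z)$. By degree theory, $(w,z)$ is a value of $M$. The corresponding endpoints satisfy $\langle\xi,z^\pm-z\rangle\le-\Lambda+A'+1$. Take $\Lambda$ large. ∎

Put $A_3=A_2+A_1\sqrt m$ and $R_0=A_3^2+2$. A *seed* is a set
$$B_{12}^3\times\{|z-z^0|<R_0\}$$
whose centre $z^0$ lies above a fixed depth threshold. We choose the threshold so that Lemmas 7 and 8 apply within distance $R_0+1+A_3$ of $z^0$.

**Proposition 9.** *A convex set containing one seed contains every seed.*

*Proof.* Suppose that $C$ contains the seed centred at $z^0$. Let $w\in B_{12}^3$, and let $z$ satisfy $R_0\le s<R_0+1$, where $s=|z-z^0|$. Apply Lemma 8 with $\xi=(z-z^0)/s$.

If $\|z'-z^\pm\|_\infty\le A_1$, then $\langle\xi,z'-z\rangle\le-2$ and $|z'-z|\le A_3$. Hence
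$$|z'-z^0|^2\le s^2-4s+A_3^2<(R_0-1)^2+A_3^2<R_0^2.$$
By Lemma 7 both endpoints lie in $C$, so $(w,z)\in C$.

Thus $C$ contains every seed whose centre is within $1$ of $z^0$. The set of centres is connected, which finishes the proof. ∎

## 6. Three points produce a seed

**Proposition 10.** *There are three points, placed as in the Theorem, whose convex hull contains a seed.*

Choose deeper and deeper points $X_k$ with $w=0$ and depth at least $k$. Apply (C) with $h_1=\mathrm{id}$ and $h_2=h_3=0$. This gives geodesics $\gamma_k(t)$, $|t|\le40$, with $\gamma_k(0)=X_k$, along which $z$ changes by $O(1)$.

For a vector $v^0\in\mathbb C^m$ to be chosen, put $Z_k=(0,\,z(X_k)+\sqrt k\,v^0)$. By (A), $d(Z_k,X_k)\to0$. Let $C_k$ be the convex hull of $\gamma_k(-40)$, $\gamma_k(40)$ and $Z_k$. We show that $C_k$ contains a seed for arbitrarily large $k$.

### Step 1. Reachable directions

For $|t|\le40$, let $V_t$ be the set of $v\in\mathbb C^m$ for which there are $Y_k\in C_k$ and $M_k\to\infty$ with
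$$d(Y_k,\gamma_k(t))\to0,\qquad (z(Y_k)-z(X_k))/M_k\to v.$$
Thus $v^0\in V_0$.

For $0\le\sigma\le1$ we have $E(b,\sigma\lambda)=\sigma E(b,\lambda)(1+O(\lambda))$ in each coordinate. By (B), along segments whose lengths tend to zero, $z$ is affine in $\lambda$, up to a relative error $o(1)$ and an additive error $O(1)$. Moving $Y_k$ towards $\gamma_k(t)$, we may therefore replace $M_k$ by any smaller sequence tending to infinity. Two vectors can thus be realized with the same $M_k$, and then so can their convex combinations. Hence $V_t$ is a convex cone.

For $0<\lambda<1$, define a homeomorphism $H_\lambda$ of $\mathbb C$ by $H_\lambda(E(b,\lambda))=-2i\lambda b$, and let it act coordinatewise. We claim that
$$H_\lambda(V_t)\subset V_{t'}\qquad\text{when }0<|t-t'|\le40,\ \lambda=r_{|t-t'|}.\tag{6}$$
Let $Y_k$ realize $v=E(b,\lambda)\in V_t$. The segment from $\gamma_k(t')$ to $Y_k$ has length tending to $|t-t'|$. Its vector $b_k$ in (B) therefore satisfies $b_k/M_k\to b$. Its point with disc parameter $M_k^{-1/2}$ has $z$-displacement $M_k^{1/2}(-2ib+o(1))$. This proves (6).

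### Step 2. An open set of directions

Let $H=H_{r_1}$. If $v=E(b,r_1)$ and $\eta=b/|b|$, then $H(v)=(1+r_1\eta)v$ and $\arg(iH(v))=\arg\eta$. It follows that $H$ preserves the half-plane $0<\arg(iv)<\pi$ and strictly increases $\arg(iv)$ there.

Along the orbit of $1$, this argument tends to $\pi$ in forward time and to $0$ in backward time. The ratio $|H(v)|/|v|$ tends to $1-r_1$ and $1+r_1$ respectively. Consequently
$$H^l(1)\to0\quad\text{as }l\to\pm\infty.$$
Also, $1$ and $H^2(1)$ are linearly independent over $\mathbb R$.

Choose $v^0_j=H^{-2jK}(1)$ for $j=1,\dots,m$. As $K\to\infty$, the vector $H^{2jK}v^0$ tends to the $j$-th standard basis vector, and $H^{2jK+2}v^0$ tends to $H^2(1)$ times that basis vector. Fix $K$ so large that these $2m$ vectors form a real basis of $\mathbb C^m$.

Applying (6) between times $0$ and $1$ gives $H^2V_0\subset V_0$. So the convex cone $V_0$ contains this basis and has nonempty interior. By (6) again, $V_{40}\cap V_{-40}$ contains $H_{r_{40}}(V_0)$, and hence contains a simplex $Q$ with nonempty interior $Q^\circ$.

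Choose one sequence $M_k\le\sqrt k$ that realizes the vertices of $Q$ at both times. It then realizes all of $Q$. From now on use the coordinates
$$(w,\zeta),\qquad\zeta=(z-z(X_k))/M_k.$$
Pass to a subsequence so that $w(\gamma_k(\pm40))\to a^\pm$. Then $a_1^\pm=\pm r_{40}$ and $|a_2^\pm|,|a_3^\pm|\le\varepsilon$. Let $\mathcal L$ be the set of limits, in these coordinates, of sequences $Y_k\in C_k$. We have shown that
$$\{a^\pm\}\times Q\subset\mathcal L.$$

### Step 3. Continuous approximation

*Every continuous map from a compact polyhedron to $\mathcal L$ is a uniform limit of continuous maps into $C_k$.*

By (A) and (B), if two points in a fixed compact coordinate region are within a small distance $\delta$ in these coordinates, the segment between them has coordinate diameter $O(\delta)+o(1)$.

Triangulate the polyhedron finely, order its vertices, and approximate their images by points of $C_k$. Extend over the simplices by successive geodesic coning. The resulting maps are continuous and take values in $C_k$. Their error is $O(\delta)+o(1)$, where $\delta$ bounds the oscillation of the given map on a simplex. Refining the triangulation slowly with $k$ proves the assertion.

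Applying this to inclusion maps and using degree theory, we see that every compact subset of the interior of $\mathcal L$ lies in $C_k$ for large $k$.

### Step 4. Filling out the $w$-coordinates

*Let $t\in\{20,40\}$ and $i\in\{1,2,3\}$. Suppose that $\{w^\pm\}\times Q^\circ\subset\mathcal L$, that $d(w_i^-,w_i^+)=2t$, and that $|w_j^\pm|\le\varepsilon$ for $j\ne i$. Suppose that the midpoint $w_i$ of $w_i^-$ and $w_i^+$ lies in $B_{13}$. Then $\{w\}\times Q^\circ\subset\mathcal L$ for every choice of $w_j\in B_{t-1}$, $j\ne i$.*

Let $v^\pm$ range over the closed Euclidean polydiscs of radius $2\varepsilon$ about $w^\pm$. Put $r=\tanh(\frac12d(v_i^-,v_i^+))$. We now fix $\varepsilon$. By (1) and compactness, there is an absolute $\varepsilon\le\frac14$ for which these polydiscs lie in $\Delta^3$, the midpoint of $v_i^\pm$ lies in $B_{40}$, and
$$r\le r_{50},\qquad r_{t-1}+6\varepsilon<r^2.$$

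Let $h_i$ be the automorphism with $h_i(\pm r)=v_i^\pm$. For $j\ne i$ put
$$h_j(\lambda)=\frac{w_j}{r^2}\cdot\frac{r^2-\lambda^2}{1-r^2\lambda^2}+\frac{\lambda(\lambda+r)}{2r^2}v_j^++\frac{\lambda(\lambda-r)}{2r^2}v_j^-.$$
Then $|h_j|<1$ on $\Delta$, $h_j(0)=w_j$ and $h_j(\pm r)=v_j^\pm$.

Fix $\zeta^0\in Q^\circ$. Let $Y_k^\pm$ be the points with parameters $\pm r$ on the disc that (C) gives at $(h(0),\zeta^0)$. They depend continuously on $(v^-,v^+)$. Their $w$-coordinates are within $\varepsilon$ of $v^\pm$, and their $\zeta$-coordinates are $\zeta^0+o(1)$.

Let $Q'\subset Q^\circ$ be a cube centred at $\zeta^0$. Step 3 gives continuous maps $\phi_k^\pm:Q'\to C_k$ converging uniformly to $\zeta\mapsto(w^\pm,\zeta)$. Consider the map of the variables $(v^\pm,\zeta^\pm)$ given by
$$v^\pm\mapsto v^\pm-w(Y_k^\pm)+w(\phi_k^\pm(\zeta^\pm)),\qquad
\zeta^\pm\mapsto\zeta^\pm-\zeta(\phi_k^\pm(\zeta^\pm))+\zeta(Y_k^\pm).$$
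For large $k$ it takes the product of the two polydiscs and two copies of $Q'$ into itself. By Brouwer's theorem it has a fixed point.

At the fixed point, $Y_k^\pm=\phi_k^\pm(\zeta^\pm)\in C_k$, so $(h(0),\zeta^0)\in C_k$. The error in the driver coordinate is $o(1)$. Hence $v_i^\pm\to w_i^\pm$ at these fixed points, and $h(0)\to w$. This proves the assertion.

### Conclusion

Apply Step 4 with $t=40$, $i=1$ and $w^\pm=a^\pm$. This gives $\{0\}\times B_{39}^2\times Q^\circ\subset\mathcal L$.

Now let $w\in B_{13}^3$. Choose $w_2^\pm\in B_{33}$ at distance $40$ from each other, with midpoint $w_2$. Apply Step 4 with $t=20$, $i=2$ and $w^\pm=(0,w_2^\pm,0)$. We get $B_{13}^3\times Q^\circ\subset\mathcal L$.

By Step 3, for large $k$ the set $C_k$ contains $B_{12}^3$ times a fixed ball in the coordinate $\zeta$. In the coordinate $z$, this ball is deep and its radius tends to infinity. So $C_k$ contains a seed. ∎

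## 7. The theorem for spheres

**Proposition 11.** *A convex subset $C$ of $\mathcal T_{0,e+3}$ that contains a seed is the whole space.*

*Proof.* For a sparse triple or quadruple $J$, say that $C$ has property $(*_J)$ if it contains all sufficiently deep points with $w\in B_{12}^J$. Here the required depth may depend on $C$. For a triple, Proposition 9 shows that $(*_J)$ is equivalent to containing a seed.

**Claim.** *If $J$ is a triple and $J\cup\{j\}$ is a sparse quadruple, then $(*_J)$ is equivalent to $(*_{J\cup\{j\}})$.*

Call a relatively compact set $W\subset\Delta$ *held* if $C$ contains all sufficiently deep points of the chart for $J\cup\{j\}$ with $w\in B_{12}^J\times W$. Finite unions of held sets are held.

We enlarge held sets using (E). In each application, we use (5) to keep the $J$-coordinates of both endpoints in $B_{12}$. There are two rules.

1. If the Euclidean disc in $\mathbb H$ with centre $z$ and radius $A_0+1$ is held, and $\operatorname{Im}z\ge D_1$, then the concentric disc of radius $A_0+2$ is held.
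2. If a hyperbolic ball of radius $R\ge1$ is held, then so is the concentric ball of radius $R+1$, provided it lies in $B_{\rho_0}$.

For rule 1, at a point $z'$ of the larger disc use $v=z-z'$. The absolute constant $D_1$ is chosen so that (E) applies with $V=A_0+2$, and so that the hyperbolic $10$-neighbourhood of the disc lies in $\mathbb H$. For rule 2, use (5) in the coordinate $w_j$ as well. Here $\rho_0$ is an absolute integer chosen below.

By rule 1, once one such Euclidean disc is held, every compact subset of $\{\operatorname{Im}z\ge D_1\}$ is held. Fix a hyperbolic unit ball in this half-plane. Choose $\rho_0\ge12$ so that $B_{\rho_0}$ contains a concentric ball of integer radius that contains $B_{12}$, and also contains one of the discs in rule 1.

If $(*_J)$ holds, a sufficiently high Euclidean disc is held. By rule 1 the fixed unit ball is held, and by rule 2 so is $B_{12}$. Conversely, if $B_{12}$ is held, then so is $B_{\rho_0}$, and therefore so is every compact subset of the half-plane. Thus $C$ contains a seed for $J$. This proves the claim.

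Since $e\ge20N_*$, for any two sparse triples there is a third that is disjoint from both and has sparse union with each. Exchanging one element at a time shows that $(*_J)$ is independent of $J$. Call this property $(*)$.

Let $G$ be the finite index group of mapping classes fixing the punctures $0$ and $\infty$. It is generated by the usual twists and half twists of the annular braid group. In our coordinates these are
$$\tau_j:\ z_j\mapsto z_j+1,\qquad\qquad\sigma_j:\ z_j\mapsto1-z_j,\quad z_{j\pm1}\mapsto z_{j\pm1}+z_j.$$
The $\tau_j$ generate the stabilizer of the base chamber. The class $\sigma_j$ exchanges the base chamber with its neighbour across the wall $0<z_j<1$.

Given $j$, choose a triple $J\not\ni j$ with $J\cup\{j\}$ sparse. The twist $\tau_j$ preserves $(*_J)$. In the chart for $J\cup\{j\}$, the class $\sigma_j$ sends $w_j$ to $-w_j$, fixes the other $w$-coordinates, and changes $z$ by a bounded amount. So it preserves $(*_{J\cup\{j\}})$.

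Every $G$-translate of $C$ therefore has $(*)$. By Proposition 9, each contains a fixed seed $U$. Thus $G\cdot U\subset\operatorname{int}C$.

The Teichmüller flow over $\mathcal T/G$ preserves a finite measure of full support, the Masur–Veech measure [Ma2]. By Poincaré recurrence, almost every ray from $U$ meets $G\cdot U$ at arbitrarily large times. Lemma 1 gives $C=\mathcal T$. ∎

Propositions 10 and 11 prove the Theorem for $g=0$.

## 8. Positive genus

### 8.1. Plumbing

For a multicurve $\Gamma$, let $\mathcal T_\Gamma$ be the stratum of augmented Teichmüller space where $\Gamma$ is pinched. Choose holomorphically varying local coordinates $x,x'$ on the two sides of each node. Open the nodes by gluing $xx'=t_a=e^{2\pi iy_a}$, $a\in\Gamma$. We use three standard facts. For the first two see [HK] and [Ma3]; the third is the usual normal families argument.

**(P1)** The base point $X\in\mathcal T_\Gamma$ and the parameters $t$ are holomorphic coordinates near the stratum, modulo Dehn twists about $\Gamma$. Over a simply connected region of the stratum, $(X,y)$ are holomorphic coordinates on $\mathcal T$ when the $\operatorname{Im}y_a$ are large, locally uniformly in $X$.

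**(P2)** The spaces of quadratic differentials extend to a vector bundle over $t=0$. There the fibre consists of differentials that may have double poles at the nodes, with equal leading coefficients on the two sides. Convergence in the bundle implies locally uniform convergence away from the nodes and punctures.

**(P3)** Suppose that $X_k\to X\in\mathcal T_\Gamma$ and $\|\mu_k\|_\infty\le r<1$. Along a subsequence, $X_k^{\mu_k}$ converges to some $X'\in\mathcal T_\Gamma$, and the quasiconformal maps converge away from the nodes to a map $X\to X'$ with the same dilatation bound. On any component where $\mu_k\to\mu$ almost everywhere, the limit has coefficient $\mu$.

We use multicurves of two types.

* **Type I.** $\Gamma$ is a *cut system*, that is, $g$ disjoint curves with connected complement.
* **Type II.** $g=1$, and $\Gamma=\{a,b\}$ consists of two nonseparating curves bounding an annulus with one puncture, the *extra point*.

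In both cases $\mathcal T_\Gamma$ is the Teichmüller space of a sphere with at least $2g+n-1$ punctures. Call its punctures that come from nodes *feet*. In Type I, order the marked points so that paired feet have indices differing by at least $N_*$. In Type II, put the feet at $0$ and $\infty$.

Fix a sparse triple $J$. Assign to each foot a driver in $J$ at least $N_{\max}+10$ away. At the foot $0$ use the coordinate $x=u/p_1$. At a foot $p_j$ whose driver is above it, use $x=1-u/p_j$. At the other feet use the mirror images of these coordinates.

In Type II, plumbing amounts to gluing the two feet with parameter $y=y_a+y_b$ and marking the extra point at $x=e^{2\pi iy_a}$.

Append the parameters $y_a$ to the vector $z$. *Deep* now means that the base sphere is deep and that each $\operatorname{Im}y_a$ exceeds a threshold depending continuously on the gap coordinates of the base. The region above such thresholds is connected.

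**Proposition 12.** *Statements (A)–(D) hold in these coordinates, with larger constants $A(\rho,\varepsilon)$ and $A_0$ that are still independent of the surface.*

We enlarge $N_*$ to allow for these constants.

*Proof.* Statement (A) follows from the sphere case and (P3). Its upper bound again follows from holomorphicity of the chart.

*Displacement in a neck.* For the moment forget the extra point in Type II. In each coordinate $x$, the points $0,1,\infty$ are marked. So the maps of the base sphere with $|\lambda|\le r_{51}$ form a compact family in these coordinates, independently of the surface. Choose $c=c(\rho)>0$ so small that the discs $|x|\le c$, and their images under these maps, lie well inside disjoint plumbing discs.

The *neck* is the annulus between $|x'|=c$ and $|x|=c$. View it as a slab $I$ through $x=e^{-2\pi i\sigma}$. We claim that for every Teichmüller disc at a deep point,
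$$y(\lambda)-y(0)=\delta_I(\lambda\mu_q)+O_\rho(1).\tag{7}$$

By (P3), the quasiconformal map takes the neck into the plumbing annulus of the image surface. Lift it to a map $F_\lambda(\sigma)$, starting from $F_0=\mathrm{id}$.

Near the top of $I$, the function $F_\lambda(\sigma)-\sigma$ has bounded imaginary part for $|\lambda|\le r_{51}$, by (P3) and compactness. It is holomorphic in $\lambda$ and vanishes at $0$. By the Borel–Carathéodory inequality, it is $O_\rho(1)$ for $|\lambda|\le r_{50}$. The same argument in the coordinate $\sigma'=-y-\sigma$ shows that near the bottom
$$F_\lambda(\sigma)-\sigma=y(0)-y(\lambda)+O_\rho(1).$$

Let $\tilde F$ solve the Beltrami equation on the whole cylinder, with the coefficient extended by zero outside $I$. Then $F_\lambda\circ\tilde F^{-1}-\mathrm{id}$ is periodic and holomorphic on $\tilde F(I)$, and has bounded oscillation near each end. Its means on horizontal circles agree. By the maximum principle its total oscillation is $O_\rho(1)$. This proves (7). In Type II it also proves (7) for $y_a$ and $y_b$ separately, using the parts of $I$ above and below the extra point.

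*Proof of (B).* In Type I, by (P2), a normalized differential at a sufficiently deep point is arbitrarily close to a nonzero differential $f\,ds^2$ on the base sphere with at most double poles at the feet. The degree of $f$ is bounded in terms of the surface. By (P3) and Lemma 3, the formula holds for the gap coordinates.

For each neck, choose boundary circles near $|x|=c$ and $|x'|=c$ that avoid the zeros of $f$. On them, $q/d\sigma^2$ has bounded wobble and winding number. The argument principle bounds its number of zeros in the neck. Lemma 3 and (7) give the formula for $y$.

In Type II, the surface is a quotient of the cylinder by a translation. The gaps, $y_a$ and $y_b$ are all differences of consecutive marked points. The function $q/ds^2$ is elliptic of bounded degree. Its theta product is a monomial times factors $(1-u/a)^{\pm1}$ and $(1-a/u)^{\pm1}$, with boundedly many $a$ in each period. So its wobble is bounded, and Lemma 3 applies as on the sphere.

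*Proof of (C), and of (D) for a gap.* Again forget the extra point. The means of $q/d\sigma^2$ in the necks are continuous linear functionals on the bundle in (P2). At $t=0$ they are independent, and their common kernel consists of the integrable differentials on the sphere. So those differentials extend, continuously in all parameters, to differentials with mean zero in every neck.

Extend the differentials of Proposition 6 in this way. By (P3), the estimates for the sphere coordinates persist. On suitable boundary circles of a neck, the wobble and winding numbers are bounded in terms of the degrees of the polynomials used. The same is then true of the number of zeros in the neck. By the mean zero case of Lemma 3 and by (7), the change in each $y_a$ is bounded in terms of $\rho$ and those degrees alone.

*Proof of (D) for a coordinate $y_a$.* Choose a foot of $a$. By symmetry, assume that its driver lies above it. Let $P$ be a polynomial from the proof of (D), of degree $N$, and let $\beta>0$ be small. At the foot $0$ or $p_j$ respectively, take
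$$f=\frac{f_0\,P(x/\beta)}{\prod_{l=3}^{N+2}(1-u/p_l)}\qquad\text{or}\qquad f=\frac{f_0\,P(x/\beta)}{x\prod_{l=j+3}^{j+N+1}(1-u/p_l)}.$$
These define integrable differentials. Extend them with mean zero in every neck. The winding numbers in the gaps have the same signs as before, so all coordinates of $z$ change by an amount bounded in terms of $V$.

On $|x|\le c$, the differential $f\,ds^2$ is a constant times
$$xP(x/\beta)(1+o(1))\,d\sigma^2,$$
with an additional factor $(1-x)^{-1}$ in the second case. For small $\beta$, that factor is arbitrarily close to $1$ on $|x|\le4R\beta$. Choose $P$ to match the phase of the constant. The proof of (D) then shows that the displacement across $\beta/R\le|x|\le c$ is $v+O(1)$, with an absolute constant.

The rest of the neck lies between $|x|=\beta/R$ and $|x'|=c$. On the first circle, $q/d\sigma^2$ has winding number $1$ and wobble at most $2$. The other foot is far from the zeros and poles of $f/f_0$, so $f$ is a constant times $f_0(1+o(1))$ there. Thus the wobble and the number of zeros in this part of the neck have absolute bounds. Since the mean is zero, Lemma 3 bounds the displacement across any subinterval by an absolute constant. Now (7) proves (D). ∎

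Sections 5 and 6 used only (A)–(D). So **Propositions 9 and 10 hold in these coordinates**. We call the resulting seeds *$\Gamma$-seeds*.

### 8.2. From a seed to the whole space

Let $C\subset\mathcal T$ be convex. Let $C_\Gamma\subset\mathcal T_\Gamma$ be the set of points having a neighbourhood whose intersection with $\mathcal T$ lies in $C$. Say that $\Gamma$ is *captured* if $C_\Gamma=\mathcal T_\Gamma$. We record four observations.

**(i)** *If $\Gamma$ has connected complement or is of Type II, then $C_\Gamma$ is convex.*

Let $X$ lie on a segment with endpoints in $C_\Gamma$, and let $X_k\to X$ with $X_k\in\mathcal T$. Extend the differential of the segment to $X_k$ by (P2), forgetting the extra point in Type II. By (P3), the endpoints of the corresponding segments through $X_k$ converge to the given endpoints. So $X_k\in C$ for large $k$.

**(ii)** *If $\Gamma$ is of Type I or II and $C$ contains a $\Gamma$-seed, then $\Gamma$ is captured.*

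By Proposition 9, $C$ contains all $\Gamma$-seeds. Hence $C_\Gamma$ contains a seed of the sphere. Apply (i) and Proposition 11.

**(iii)** *If $\Gamma$ is of Type I or II and some nonempty $\Gamma'\subset\Gamma$ is captured, then $\Gamma$ is captured.*

Take a $\Gamma$-seed and let $\operatorname{Im}y_a\to\infty$ for $a\in\Gamma'$, keeping the other coordinates of its centre fixed. These seeds accumulate on a compact subset of $\mathcal T_{\Gamma'}$, so eventually they lie in $C$. Apply (ii).

**(iv)** *If the positively weighted captured multicurves are dense in the space $\mathcal{PMF}$ of projective measured foliations, then $C=\mathcal T$.*

The rays from a point of $C$ are parametrized homeomorphically by $\mathcal{PMF}$ [HM]. The Strebel ray of a weighted multicurve $\Gamma$ converges to a point of $\mathcal T_\Gamma$ (see [HS]). Apply Lemma 1.

**Lemma 13.** *Let $n$ be large. If a convex set $C\subset\mathcal T_{1,n}$ captures a nonseparating curve $a$, then $C=\mathcal T_{1,n}$.*

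*Proof.* Let $\{a,b\}$ be of Type II. By (iii) it is captured. Hence the convex set $C_b\subset\mathcal T_b=\mathcal T_{0,n+2}$ contains the intersection of $\mathcal T_b$ with a neighbourhood of $\mathcal T_{\{a,b\}}$.

On this sphere, $a$ surrounds two punctures. Choose a chart in which $a$ is the core of gap $1$, with $1\notin J$. Letting $\operatorname{Im}z_1\to\infty$ shows that $C_b$ contains a seed. By Proposition 11, $b$ is captured.

A generic isotopy crosses punctures one at a time. So every curve isotopic to $a$ in the closed torus is captured. This set of curves is invariant under the kernel of $\operatorname{Mod}_{1,n}\to\mathrm{SL}_2(\mathbb Z)$, a normal subgroup that contains a pseudo-Anosov element [Kr]. Its closure in $\mathcal{PMF}$ contains the attracting fixed points of all conjugates of that element. These are dense, since the mapping class group acts minimally on $\mathcal{PMF}$. Apply (iv). ∎

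**Proof of the Theorem for $g\ge1$.** Fix a cut system $\Gamma$. By Proposition 10, there are three points, placed as stated, whose hull $C$ contains a $\Gamma$-seed. By (ii), $\Gamma$ is captured. If $g=1$, Lemma 13 finishes the proof.

Suppose that $g\ge2$. Let $a\in\Gamma$ and $\Gamma'=\Gamma\setminus\{a\}$. By (i), $C_{\Gamma'}$ is a convex subset of $\mathcal T_{\Gamma'}=\mathcal T_{1,n+2g-2}$. It captures $a$, because $C$ captures $\Gamma$. By Lemma 13, $\Gamma'$ is captured. By (iii), so is every cut system containing $\Gamma'$.

Any two cut systems are connected by changing one curve at a time. On a closed surface this is due to Hatcher and Thurston [HT]; with punctures, one also moves curves across punctures one at a time. Thus every cut system is captured. Weighted cut systems are dense in $\mathcal{PMF}$ by minimality, so (iv) gives $C=\mathcal T$. ∎
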